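\documentclass[11pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\kk}{\Bbbk}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\wt}{\widetilde}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}

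\begin{document}

\title[Klein's conjecture on contact transformations]
{Rigidity of polarizations and Klein's conjecture on birational contact transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Birational contact transformations, Cremona groups, automorphisms of Poisson fields, Newton polygons}
\subjclass[2020]{Primary: 14E07; Secondary: 53D10, 17B63}

\begin{abstract}
Klein conjectured that the birational contact transformations of the plane are generated by the Cremona transformations and the Legendre transformation. We disprove this over every field of characteristic $0$. The contact Cremona group has a quotient isomorphic to an infinite direct sum of copies of $\Z/2$ in which all of Klein's generators become trivial. Moreover, no set of maps of bounded degree completes them to a generating set. The proof rests on a rigidity theorem for the Poisson function field of the cotangent bundle of a two-dimensional torus, which is obtained by studying supports of Laurent polynomials.
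\end{abstract}

\maketitle

\section{Introduction}

\subsection{Birational contact transformations}
The theorem of Noether and Castelnuovo says that the birational maps of the complex projective plane are generated by linear and quadratic ones. Dimension three is very different. Hudson and Pan showed that the Cremona group of $\PP^3$ is not generated by maps of bounded degree, see \cite{Pa}. Blanc, Lamy and Zimmermann \cite{BLZ} mapped this group onto an infinite direct sum of copies of $\Z/2$.

A classical group lies between these two. Let $\kk$ be a field of characteristic $0$ and $K=\kk(x,y,p)$ be the function field of the variety of line elements of the plane. The \emph{contact Cremona group} is
\[
\Cont(\kk)=\{g\in\operatorname{Aut}_\kk K \mid g(dy-p\,dx)\in K^\times\cdot(dy-p\,dx)\}.
\]
Each Cremona transformation $(x,y)\mapsto(X,Y)$ of the plane extends to an element of $\Cont(\kk)$ by $p\mapsto (Y_x+pY_y)/(X_x+pX_y)$. These elements are called \emph{point transformations}. Projective duality provides one more element, the \emph{Legendre transformation}
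\[
(x,y,p)\mapsto(p,\,xp-y,\,x).
\]
Klein's conjecture, which goes back to his lectures \cite{Kl}, asserts that these maps generate $\Cont(\mathbb{C})$.

Birational contact transformations were later studied by Keller \cite{Ke}. Gizatullin \cite{Gi} proved the analog of the conjecture for polynomial automorphisms of affine $3$-space. Cerveau and D\'eserti \cite{CD} investigated $\Cont(\mathbb{C})$ and several of its subgroups, and recorded the birational case as open. We know of no later progress on it. In this paper we show that the conjecture is false.

\subsection{A rigidity theorem for polarizations}
Contact transformations are the homogeneous Poisson automorphisms of a field in four variables, and our approach has features in common with the work of Levitt and Yakimov \cite{LY} on automorphisms of Poisson function fields. They work in a torus chart, where the bracket is graded by a lattice, and control an automorphism through the convex geometry of its support. This reduces their problem to Hamiltonian flows attached to a single ray. Those are then excluded by \emph{bi-integrality}, the requirement that both the map and its inverse be given by Laurent polynomials.

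Similar ingredients appear here in the opposite direction. Our counterexamples are built from flows attached to rays. The main point is that a space of functions which is integral both before and after such a map has very small support.

Let $T$ be the torus $z_0z_1z_2=1$. Its lattices of characters and cocharacters are
\[
M=\Z^3/\Z(1,1,1),\qquad N=\{w\in\Z^3\mid w_0+w_1+w_2=0\}.
\]
Set $\|w\|^2=(w_0^2+w_1^2+w_2^2)/2$, and let $\rho$ be the cyclic permutation of the coordinates. The functions on the cotangent bundle of $T$ are generated by the characters $z^m$, $m\in M$, and the momenta $\theta_w$, $w\in N$. For a primitive $v\in N$, put
\begin{equation}\label{phi}
\phi_v(z^m)=z^m\prod_{i=0}^2\theta_{\rho^iv}^{\pair{\rho^iv}{m}},\qquad \phi_v(\theta_w)=\theta_w .
\end{equation}
Products of this shape are familiar from the Horn--Kapranov uniformization \cite{Ka}. The surface $T/\langle\rho\rangle$ is rational, and $\phi_v$ descends to an element of $\Cont(\kk)$. These elements generate an abelian group $\Phi$.

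A \emph{polarization} is an image $F$ of the subfield $F_0=\kk(x,y)$ under $\Cont(\kk)$. Each nonzero finite dimensional subspace $V\subset K$ has a degree $\deg_FV$ on the projective line over $F$ with function field $K$.

\begin{thmA}
Let $\kk$ be algebraically closed of characteristic $0$ and $v\in N$ be primitive with $\|v\|^2>300$. Let $V\subset K$ be a finite dimensional subspace whose ratios generate a field of transcendence degree at least $2$. If
\[
\deg_{F_0}V=\deg_{F_0}\phi_v(V),
\]
then only finitely many polarizations $F$ minimize $\deg_FV$, and all of them lie in the $\Phi$-orbit of $F_0$.
\end{thmA}

A more precise form is proved in Section \ref{Rig}. The hypothesis amounts to a bi-integrality condition, and it confines the support of $V$ to a small hexagon. A few Hamiltonian derivations, each deleting an extremal edge, then suffice to isolate any one term of a function. This bounds the multiplicities of $V$ along the divisors of an arbitrary polarization. Deducing the minimality of a degree from such bounds is the Noether--Fano method, as in \cite{IM}.

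\subsection{Quotients of the contact Cremona group}
By the degree of $g\in\Cont(\kk)$ we mean its degree as a birational map of $\PP^3$ with affine coordinates $x,y,p$.

\begin{thmB}
For every field $\kk$ of characteristic $0$ there is a surjective homomorphism
\[
\chi\colon\Cont(\kk)\longrightarrow\bigoplus_{\N}\Z/2
\]
with the following properties.
\begin{enumerate}
\item[(i)] It vanishes on all point transformations and on the Legendre transformation.
\item[(ii)] It takes finitely many values on each set of elements of bounded degree.
\item[(iii)] $\chi(\phi_v)\neq0$ for every primitive $v\in N$ with $\|v\|^2>300$.
\end{enumerate}
\end{thmB}

Thus Klein's conjecture fails, and $v=(1,17,-18)$ gives an explicit counterexample defined over $\Q$. Even the normal closure of Klein's generators has infinite index, and this remains true after adding any set of maps of bounded degree. In addition, $\Cont(\kk)$ is neither simple nor perfect.

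In Section \ref{Walls} we use Theorem A to make the set of polarizations a space with walls, in the sense of Haglund and Paulin \cite{HP}. The homomorphism $\chi$ counts walls modulo $2$. This is modeled on the counts of Sarkisov links in \cite{LZ,BLZ}, but the minimal model program is not needed. Theorem B is proved in Section \ref{Klein}. The proofs do not depend on results from the papers cited above. We have not tried to optimize the constant $300$.

The following notation is used throughout. We set $\N=\{0,1,\ldots\}$. The norm on $M\otimes\R$ dual to $\|\cdot\|$ is denoted by the same symbol. We fix a set $\RR$ of representatives of the primitive vectors of $N$ modulo the six rotations $\pm\rho^i$, and call $v\in\RR$ \emph{long} if $\|v\|^2>300$. For a valuation $\nu$ and a finite dimensional space $U\neq0$, we write $\nu(U)=\min_{f\in U}\nu(f)$.

\section{A rigidity theorem}\label{Rig}

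\subsection{The setting and the main statement}\label{setting}
The field $\kk$ is assumed to be algebraically closed until \S\ref{proofB}. Let $L=\kk(x,y,\xi,\eta)$, embed $K$ in $L$ by $p=-\xi/\eta$, and put
\[
\lambda=\xi\,dx+\eta\,dy=\eta\,(dy-p\,dx).
\]
The symplectic form $d\lambda$ makes $L$ a Poisson field, with $\{\xi,x\}=\{\eta,y\}=1$. The elements of $K\eta^a$ are called homogeneous of degree $a$. If $g\in\Cont(\kk)$ multiplies $dy-p\,dx$ by $h\in K^\times$, we extend it to $L$ by $g(\eta)=\eta/h$. This identifies $\Cont(\kk)$ with the group of automorphisms of $L$ that preserve $\lambda$ and each $K\eta^a$.

Next we construct the torus chart. With indices taken modulo $3$, let
\[
\sigma_1=\sum_i z_i,\quad \sigma_2=\sum_i z_i^{-1},\quad \sigma_3=\sum_i z_i/z_{i+1},\quad \sigma_4=\sum_i z_{i+1}/z_i .
\]
The symmetric functions on $T$ form the field $\kk(\sigma_1,\sigma_2)$, and $\sigma_3$ is not symmetric. Hence $\kk(T)^\rho=\kk(\sigma_1,\sigma_2,\sigma_3)$. The identities
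\[
\sigma_3+\sigma_4=\sigma_1\sigma_2-3,\qquad \sigma_3\sigma_4=\sigma_1^3+\sigma_2^3-6\sigma_1\sigma_2+9
\]
give a cubic equation for $(\sigma_1,\sigma_2,\sigma_3)$ with a double point at $(3,3,3)$. Projecting from this point, we identify $\kk(T)^\rho$ with $F_0=\kk(x,y)$ by
\begin{equation}\label{xy}
x=\frac{\sigma_1-3}{\sigma_3-3},\qquad y=\frac{\sigma_2-3}{\sigma_3-3}.
\end{equation}

Let $\kk[\theta]$ be the symmetric algebra of $N\otimes\kk$, and write $\theta_w$ for the linear form given by $w\in N\otimes\kk$. The ring
\[
S=\kk[T]\otimes\kk[\theta]
\]
is factorial and is graded by the degree in $\theta$. Let $\wt L$ be its field of fractions. The permutation $\rho$ acts by $z^m\mapsto z^{\rho m}$ and $\theta_w\mapsto\theta_{\rho w}$. Fix dual bases $m',m''$ of $M$ and $w',w''$ of $N$, and define $\xi,\eta\in\wt L$ by
\begin{equation}\label{lambda}
\xi\,dx+\eta\,dy=\theta_{w'}\,d\log z^{m'}+\theta_{w''}\,d\log z^{m''}.
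\end{equation}
The right side does not depend on the bases, so it is $\rho$-invariant. Thus $\xi,\eta$ are $\rho$-invariant, and they form a basis of the linear forms in $\theta$ over $\kk(T)$. This identifies $L$ with $\wt L^\rho$. The Poisson bracket extends to $\wt L$, where
\begin{equation}\label{bracket}
\{\theta_w,z^m\}=\pair{w}{m}z^m,\qquad \{\theta_{w'},\theta_{w''}\}=\{z^{m'},z^{m''}\}=0.
\end{equation}

\begin{lemma}
For each primitive $v\in N$, formula \eqref{phi} defines an automorphism of $\wt L$ that restricts to an element of $\Cont(\kk)$. These automorphisms commute with each other, and $\phi_{\rho v}=\phi_v$, $\phi_{-v}=\phi_v^{-1}$.
\end{lemma}

\begin{proof}
We have $v+\rho v+\rho^2v=0$. It follows from this and \eqref{phi} that $\phi_v$ preserves degrees, commutes with $\rho$, and satisfies the stated relations. By \eqref{lambda},
\[
\phi_v(\lambda)-\lambda=\sum_i\theta_{\rho^iv}\,d\log\theta_{\rho^iv}=d\Big(\sum_i\theta_{\rho^iv}\Big)=0. \qedhere
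\]
\end{proof}

So the elements of $\Phi$ are the finite products $\prod_{w\in\RR}\phi_w^{n_w}$ with $n_w\in\Z$.

As in \cite{KK}, let $\MM$ be the semigroup of nonzero finite dimensional $\kk$-subspaces of $K$, in which $VW$ is the span of all products. For $V\in\MM$, let $\kk(V)$ be the field generated by the ratios of elements of $V$, and set
\[
\vol V=\limsup_{n\to\infty}n^{-3}\dim V^n .
\]
Since $\dim V^n$ is nondecreasing, $\vol V^k=k^3\vol V$.

\begin{definition}\label{pol}
Let $F=g(F_0)$ be a polarization, and let $x',y',\xi',\eta'$ be the images of $x,y,\xi,\eta$ under $g$. Each $V\in\MM$ has a multiple $hV$, with $h\in L$ homogeneous, that consists of binary forms in $F[\xi',\eta']$ without a common factor. Their degree is denoted by $\deg_FV$. We put
\[
\mu(V)=\min_F\deg_FV,\qquad \Min(V)=\{F\mid \deg_FV=\mu(V)\},
\]
where $F$ runs over all polarizations.
\end{definition}

The number $\deg_FV$ is the degree of the moving part of the linear system defined by $V$ on the curve with function field $K=F(\xi'/\eta')$ over $F$. So it does not depend on $g$, and
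\[
\deg_F(VW)=\deg_FV+\deg_FW,\qquad \deg_{g(F)}g(V)=\deg_FV .
\]
It vanishes exactly when $\kk(V)\subseteq F$. If $U=hV$ for a homogeneous $h\in L^\times$ of degree $a$, then
\begin{equation}\label{product}
\deg_FV=a-\sum_\pi\deg\pi\cdot\ord_\pi(U),
\end{equation}
where $\pi$ runs over the irreducible forms in $F[\xi',\eta']$ up to scalars. Note also that each polarization is algebraically closed in $K$.

Abbreviate $\deg_0=\deg_{F_0}$. For $v\in\RR$, consider the additive function
\[
\delta_v\colon\MM\to\Z,\qquad \delta_v(V)=\deg_0V-\deg_0\phi_v(V).
\]
The following result contains Theorem A.

\begin{theorem}\label{rigid}
Let $v\in\RR$ be long. Assume that $V\in\MM$ satisfies $\delta_v(V)=0$ and that $\kk(V)$ has transcendence degree at least $2$. Then:
\begin{enumerate}
\item[(i)] $\Min(V)$ is a finite subset of the $\Phi$-orbit of $F_0$;
\item[(ii)] there are $P,P'\in\Min(V)$ such that $\delta_v=\deg_P-\deg_{P'}$ on all of $\MM$;
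\item[(iii)] $\mu(V)>0$ and $\vol V\leq\mu(V)^3/\|v\|^2$.
\end{enumerate}
\end{theorem}

\subsection{Integral forms and their supports}
Write each $f\in S$ as $f=\sum_{m\in M}z^mf_m$ with $f_m\in\kk[\theta]$. If $f$ is $\rho$-invariant, then $f_{\rho m}=\rho(f_m)$.

\begin{definition}
An \emph{integral form} of $V\in\MM$ of degree $a$ is a subspace $U=hV$ of $S$, with $h\in L$ homogeneous of degree $a$, whose elements have no common prime factor in $S$. Its \emph{support} is
\[
\Supp U=\{m\in M\mid f_m\neq0\text{ for some }f\in U\}.
\]
It is \emph{bi-integral} for $\phi\in\Phi$ if $\phi(U)$ is an integral form of $\phi(V)$.
\end{definition}

The elements of an integral form lie in $L$, so they are $\rho$-invariant.

The cube of any $V\in\MM$ has an integral form. Indeed, choose a homogeneous $h\in\wt L$ such that $hV$ lies in $S$ and has no common prime factor. The space $\rho(h)V$ has the same properties, so $\rho(h)/h$ is a unit of $S$. Hence $h\,\rho(h)\,\rho^2(h)V^3$ is an integral form of $V^3$.

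For an integral form $U$, a primitive $w\in N$ and $n\in\Z$, put
\begin{equation}\label{o}
o_w(n)=\ord_{\theta_w}\phi_w^n(U)=\min_{f\in U,\;m\in M}\big(n\pair{w}{m}+\ord_{\theta_w}f_m\big).
\end{equation}
This is a concave function of $n$, and
\begin{equation}\label{osym}
o_w(0)=0,\qquad o_{\rho w}(n)=o_w(n),\qquad o_{-w}(n)=o_w(-n).
\end{equation}

\begin{lemma}\label{degree}
Let $U$ be an integral form of $V$ of degree $a$, and let $\phi=\prod_{w\in\RR}\phi_w^{n_w}$. Then $\phi(V)$ has an integral form, and
\begin{equation}\label{degphi}
\deg_0\phi(V)=a-3\sum_{w\in\RR}o_w(n_w).
\end{equation}
The form $U$ is bi-integral for $\phi$ if and only if $o_w(n_w)=0$ for all $w\in\RR$.
\end{lemma}

\begin{proof}
By Gauss's lemma, $U$ has no common factor in $\kk(T)[\theta]=\kk(T)[\xi,\eta]$. Hence $\deg_0V=a$.

The linear forms $\theta_{\rho^iw}$, for $w\in\RR$ and $0\leq i\leq2$, are pairwise nonproportional. The map $\phi$ is an automorphism of the ring obtained from $S$ by inverting those with $n_w\neq0$. So $\phi(U)$ lies in this ring and has no common prime factor there. By \eqref{o} and \eqref{osym}, its order along $\theta_{\rho^iw}$ is $o_w(n_w)$. Therefore
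\[
\prod_{w\in\RR}(\theta_w\theta_{\rho w}\theta_{\rho^2w})^{-o_w(n_w)}\cdot\phi(U)
\]
is an integral form of $\phi(V)$. All assertions follow from this.
\end{proof}

In particular, $\delta_v(V)=3o_v(1)$. So $\delta_v(V)=0$ means precisely that $U$ is bi-integral for $\phi_v$. Applying \eqref{degphi} to cubes, we also obtain
\begin{equation}\label{invariance}
\delta_v\circ\phi=\delta_v\qquad\text{for all }\phi=\prod_{w\in\RR\setminus\{v\}}\phi_w^{n_w}.
\end{equation}

\begin{lemma}\label{hexagon}
Let $U$ be an integral form of $V$ of degree $a$, and let $w\in\RR$.
\begin{enumerate}
\item[(i)] If $U$ is bi-integral for $\phi_w^n$, then $|n|\,\|w\|\,\|m\|\leq 2a/\sqrt3$ for all $m\in\Supp U$.
\item[(ii)] If $U$ is bi-integral for $\phi_w$, then $\vol V\leq a^3/\|w\|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $f\in S$ satisfy $\phi_w^n(f)\in S$. Then $f_m$ is divisible by
\begin{equation}\label{divisor}
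\prod_{i=0}^2\theta_{\rho^iw}^{\max(0,\,-n\pair{\rho^iw}{m})}.
\end{equation}
The three numbers $\pair{\rho^iw}{m}$ add up to $0$. So \eqref{divisor} has degree $|n|\,|m|_w$, where
\[
|m|_w=\max_i|\pair{\rho^iw}{m}|.
\]
Hence $|n|\,|m|_w\leq a$ on $\Supp U$. One of the six vectors $\pm\rho^iw$ makes an angle of at most $\pi/6$ with $m$, which gives $|m|_w\geq\frac{\sqrt3}{2}\|w\|\,\|m\|$.

(ii) The same divisibility, with $n=1$, holds for the elements of $U^k$. Thus
\[
\dim V^k\leq\sum_{|m|_w\leq ka}\big(ka-|m|_w+1\big).
\]
The sublattice $\Z w+\Z\rho w$ has index $\|w\|^2$ in $N$. So the hexagon $|m|_w\leq1$ has area $3/\|w\|^2$ with respect to the lattice $M$. The sum counts the lattice points in a pyramid of height $ka$ over the hexagon $|m|_w\leq ka$, and therefore equals $(ka)^3/\|w\|^2+O(k^2)$.
\end{proof}

\subsection{Deleting extremal edges}
By \eqref{bracket}, the operator $\{\theta_w,-\}-k$ deletes the terms of $f\in S$ on the line $\pair{w}{m}=k$ and rescales the others. We use these operators to cut a support down to a single point.

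\begin{lemma}\label{edges}
Let $v$ be long, and let $U$ be an integral form of degree $a>0$ which is bi-integral for $\phi_v$. There is an integer $r$ with $0\leq r<a/5$ that has the following property. Let $\nu$ be a real valuation of $\wt L$, trivial on $\kk$, and let $c\geq0$ be such that
\begin{equation}\label{loss}
\nu(\{\theta_w,f\})\geq\nu(f)-c\qquad\text{for all }w\in N,\ f\in\wt L .
\end{equation}
Then $\nu(f)\leq\nu(z^mf_m)+rc$ for all $f\in U$ and $m\in M$.
\end{lemma}

\begin{proof}
Let $u=(1,-1,0)$. Then $\|u\|=1$, and $u,\rho u$ is a basis of $N$. Let $s$ be the maximum of $|\pair{\rho^iu}{m}|$ over all $i$ and all $m\in\Supp U$. Since $\sqrt3\,\|v\|>30$, Lemma \ref{hexagon}~(i) gives $s<a/15$. We take $r=3s$.

Fix $m\in\Supp U$, put $k_i=\pair{\rho^iu}{m}$, and consider
\[
Q=\prod_{i=0}^2\ \prod_{k=-s}^{k_i-1}\big(\{\theta_{\rho^iu},-\}-k\big).
\]
This operator has $r$ factors, because $k_0+k_1+k_2=0$. Any other point $\bar m\in\Supp U$ gives a different triple with sum $0$, so $-s\leq\pair{\rho^iu}{\bar m}<k_i$ for some $i$. Hence, for $f\in U$, the element $Q(f)$ equals $z^mf_m$ times a positive integer. By \eqref{loss}, each factor of $Q$ lowers $\nu$ by at most $c$.
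\end{proof}

\subsection{The places of a polarization}
Fix a polarization $F$ and keep the notation of Definition \ref{pol}. A \emph{place of $F$} is a valuation $\nu$ of $\wt L$ whose restriction to $L$ is $\ord_\pi$ for an irreducible form $\pi\in F[\xi',\eta']$. The extension $\wt L/L$ is cyclic of degree $3$. So the value group of $\nu$ is $\frac1e\Z$, where the ramification index $e$ is $1$ or $3$.

We may take $\pi$ to be an irreducible polynomial in $x',y',\xi',\eta'$. Choose one of these variables that occurs in $\pi$, and call the other three $t_1,t_2,t_3$. Then $\pi,t_1,t_2,t_3$ are \'etale coordinates at the generic point of the hypersurface $\pi=0$. The valued field $\wt L$ embeds in
\[
\overline{\kk(t_1,t_2,t_3)}\,((\pi^{1/e})),
\]
and the partial derivatives in $\pi,t_1,t_2,t_3$ act termwise on these series.

Expand each differential form $\beta$ over $\wt L$ in exterior products of $d\pi/\pi$, $dt_1$, $dt_2$, $dt_3$. Let $\nu(\beta)$ be the least value of a coefficient.

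\begin{lemma}\label{forms}
For all $f,h\in\wt L^\times$:
\begin{enumerate}
\item[(i)] $\nu(d\log f)\geq0$, and the coefficient of $d\pi/\pi$ in $d\log f$ has residue $\nu(f)$;
\item[(ii)] $\nu(\lambda)=0$, and the coefficient of $d\pi/\pi$ in $\lambda$ has positive value;
\item[(iii)] $\nu(d\lambda\wedge d\lambda)=1$;
\item[(iv)] $\nu(\{f,h\})\geq\nu(f)+\nu(h)-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is read off from the series expansion of $f$.

The form $\lambda=\xi'dx'+\eta'dy'$ is regular along $\pi=0$. Its pullback to this hypersurface is nonzero, since a symplectic space of dimension $4$ has no isotropic subspace of dimension $3$. This gives (ii).

Part (iii) holds because $d\lambda\wedge d\lambda$ is a unit times $d\pi\wedge dt_1\wedge dt_2\wedge dt_3$. Finally, the Poisson bivector is a combination of the $\partial_\pi\wedge\partial_{t_i}$ and $\partial_{t_i}\wedge\partial_{t_j}$ with regular coefficients, so (iv) follows from (i).
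\end{proof}

Inequalities of the type (iv) define the Poisson valuations of \cite{HTWZ}.

We now describe $\nu$ in the torus chart. Define $\ell\in\frac1e\Z$ and $b\in\frac1eN$ by
\[
\ell=-\min_{w\in N\otimes\kk}\nu(\theta_w),\qquad \nu(z^m)=\pair{b}{m}.
\]
Choose a basis $\theta',\theta''$ of the linear forms in $\kk[\theta]$ with $\nu(\theta')$ as large as possible, and write $\nu(\theta')=j-\ell$, so that $j\geq0$. All linear forms not proportional to $\theta'$ have value $-\ell$. A nonzero form $h\in\kk[\theta]$ of degree $a$ is a product of linear forms, and so
\begin{equation}\label{binary}
\nu(h)=-a\ell+j\ord_{\theta'}h .
\end{equation}

\begin{lemma}\label{places}
Every place $\nu$ of $F$ has the following properties.
\begin{enumerate}
\item[(i)] $\ell\geq0$ and $j\leq1+\ell$.
\item[(ii)] Condition \eqref{loss} holds with $c=1+2\ell-j\geq0$.
\item[(iii)] If $e=3$, then $b=0$ and $\ell>0$.
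\item[(iv)] If $b\neq0$, then $j>0$ and $\theta'$ is proportional to $\theta_b$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Formula \eqref{lambda} and Lemma \ref{forms}~(i),~(ii) give $0=\nu(\lambda)\geq-\ell$. For a suitable $m$, the bracket $\{\theta',z^m\}$ is a nonzero scalar multiple of $z^m$. So $\nu(\theta')\leq1$ by Lemma \ref{forms}~(iv).

(ii) Put
\[
\Omega=d\log z^{m'}\wedge d\log z^{m''}\wedge d\log\theta'\wedge d\log\theta''.
\]
By \eqref{lambda}, $d\lambda\wedge d\lambda$ is a nonzero scalar multiple of $\theta'\theta''\Omega$. Lemma \ref{forms}~(iii) gives $\nu(\Omega)=c$. Replacing the first factor of $\Omega$ by $d\log f$ yields the form $f^{-1}\{\theta_{w'},f\}\,\Omega$, which has nonnegative value by Lemma \ref{forms}~(i). This proves \eqref{loss} for $w'$. The case of $w''$ is the same, and the general case follows by linearity. The inequality $c\geq0$ follows from (i).

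(iii) If $e=3$, then $\rho$ preserves $\nu$ and acts trivially on its residue field. Thus $\rho b=b$, which forces $b=0$. If $\ell$ were $0$, the elements $\theta'',\rho\theta'',\rho^2\theta''$ would have the same nonzero residue. This is impossible, as their sum is $0$.

(iv) By \eqref{lambda} and Lemma \ref{forms}~(i), the coefficient of $d\pi/\pi$ in $\lambda/\theta''$ has the same residue as $\theta_b/\theta''$. This residue is $0$ by Lemma \ref{forms}~(ii), since $\ell\geq0$. Hence $\nu(\theta_b)>-\ell$.
\end{proof}

The next proposition is the central estimate.

\begin{proposition}\label{local}
Let $v$ be long, and let $U$ be an integral form of degree $a>0$ which is bi-integral for $\phi_v$. Assume that
\begin{equation}\label{reduced}
o_w(n)\leq0\qquad\text{for all primitive }w\in N\text{ and all }n\in\Z.
\end{equation}
Then $\nu(U)\leq0$ for every place $\nu$ of every polarization. The inequality is strict if $\ell>0$.
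\end{proposition}

\begin{proof}
By Lemma \ref{edges} and Lemma \ref{places}~(ii), for all $f\in U$ and $m\in M$,
\begin{equation}\label{estimate}
\nu(U)\leq\nu(z^mf_m)+r(1+2\ell-j),\qquad\text{where }0\leq r<a/5.
\end{equation}
We distinguish four cases.

\emph{Case 1: $\ell>0$ and $b=0$.} Since $\theta'$ is not a common factor of $U$, some coefficient $f_m$ is not divisible by $\theta'$. By \eqref{binary}, $\nu(z^mf_m)=-a\ell$. We have $\ell\geq1/3$, so $1+2\ell-j\leq5\ell$. Now \eqref{estimate} gives $\nu(U)\leq(5r-a)\ell<0$.

\emph{Case 2: $\ell>0$ and $b\neq0$.} By Lemma \ref{places}, $e=1$, so $\ell\geq1$, and $\theta'$ is proportional to $\theta_b$. Choose $f\in U$ and $m$ with $f_m\neq0$. The product of the terms of $f$ at $m,\rho m,\rho^2m$ equals $f_m\,\rho(f_m)\,\rho^2(f_m)$. Its order along $\theta_b$ is the sum of the orders of $f_m$ along the three nonproportional forms $\theta_{\rho^ib}$, and this sum is at most $a$. By \eqref{binary}, one of the three terms has value at most $-a\ell+ja/3$. Using \eqref{estimate} and $j\leq1+\ell$, we get
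\[
\frac{\nu(U)}{a}\leq-\ell+\frac j3+\frac{1+2\ell-j}{5}\leq-\ell+\frac{1+\ell}{3}+\frac{\ell}{5}=\frac{5-7\ell}{15}<0 .
\]

\emph{Case 3: $\ell=0$ and $b\neq0$.} Lemma \ref{places} gives $e=1$ and $j=1$. Write $b=nw$ with $w$ primitive and $n\in\Z$. Then $\theta'$ is proportional to $\theta_w$, and
\[
\nu(z^mf_m)=n\pair{w}{m}+\ord_{\theta_w}f_m .
\]
The last term of \eqref{estimate} vanishes, so $\nu(U)\leq o_w(n)\leq0$.

\emph{Case 4: $\ell=0$ and $b=0$.} Here $e=1$ and $\nu\geq0$ on $S$. The Jacobian matrix of $z^{m'},z^{m''},\theta',\theta''$ with respect to $\pi,t_1,t_2,t_3$ has entries in the valuation ring. Its determinant is a unit by Lemma \ref{forms}~(iii). So the matrix of derivatives in $t_1,t_2,t_3$ has rank $3$ over the residue field, and the residues of the four functions generate a field of transcendence degree $3$. The prime ideal $\{f\in S\mid\nu(f)>0\}$ therefore has height one, and is principal. It cannot contain $U$, so $\nu(U)=0$.
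\end{proof}

It remains to identify the polarizations for which no strict inequality is forced.

\begin{lemma}\label{toric}
If $\ell=0$ for all places of a polarization $F$, then $F=\phi^{-1}(F_0)$ for some $\phi\in\Phi$.
\end{lemma}

\begin{proof}
Let $\wt K=\kk(T)(p)$ be the field of elements of degree $0$ in $\wt L$. Let $\wt F$ be the algebraic closure of $F$ in $\wt K$. By Lemma \ref{places}~(iii), $e=1$ at all places of $F$. So $\wt K$ is an everywhere unramified extension of the function field $K=F(\xi'/\eta')$ over $F$. The projective line is geometrically simply connected, and hence $\wt K=\wt F(\xi'/\eta')$ and $\wt L=\wt F(\xi',\eta')$. The places of $F$ are thus the orders along the irreducible forms in $\wt F[\xi',\eta']$.

The elements $\theta_{w'},\theta_{w''}$ are homogeneous of degree $1$. Since $\ell=0$ everywhere, they have no poles and no common zero. So they form a basis of $\wt F\xi'+\wt F\eta'$. For a primitive $w\in N$, let $\nu_w$ be the place at which $\theta_w$ vanishes. Nonproportional vectors give different places.

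By Lemma \ref{places}~(iv), the characters $z^m$ have zeros and poles only at the places $\nu_w$, and $\nu_w(z^m)=n_w\pair{w}{m}$ for integers $n_w$, almost all of which are $0$. The automorphism $\rho$ preserves $\wt F$ and fixes $\xi',\eta'$. Therefore $\nu_{\rho w}\circ\rho=\nu_w$, and $n_{\rho w}=n_w$.

Put $\phi=\prod_{w\in\RR}\phi_w^{n_w}$. By \eqref{phi}, the elements $\phi^{-1}(z^m)\in\wt K$ have neither zeros nor poles, so they lie in $\wt F$. Thus $\phi^{-1}(F_0)\subseteq\wt F\cap K=F$. Both $\phi^{-1}(F_0)$ and $F$ are algebraically closed in $K$ and have transcendence degree $2$, so they coincide.
\end{proof}

\subsection{Proof of Theorem \ref{rigid}}
Replacing $V$ by $V^3$ affects neither the hypotheses nor the conclusions. By \eqref{invariance}, the same is true of replacing $V$ by $\phi(V)$, where $\phi$ is in the group generated by the $\phi_w$ with $w\in\RR\setminus\{v\}$. We make both replacements, choosing $\phi$ so that the resulting value of $\deg_0$ is as small as possible. Then $V$ has an integral form $U$ of degree $a=\deg_0V$, and $U$ is bi-integral for $\phi_v$.

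For $w\in\RR\setminus\{v\}$, the minimality of $a$ and \eqref{degphi} give $o_w(n)\leq0$ for all $n$. The function $o_v$ is concave and vanishes at $0$ and $1$, so it is also nonpositive on $\Z$. In view of \eqref{osym}, condition \eqref{reduced} holds.

The support of $U$ contains some $m\neq0$, since otherwise $\kk(V)\subseteq\kk(\theta_{w'}/\theta_{w''})$. Lemma \ref{hexagon}~(i) then shows that $a>0$.

Proposition \ref{local} and \eqref{product} now give $\deg_FV\geq a$ for all polarizations $F$. Thus $\mu(V)=a$, and both $F_0$ and $\phi_v^{-1}(F_0)$ belong to $\Min(V)$. This proves (ii). Together with Lemma \ref{hexagon}~(ii), it also proves (iii).

Let $F\in\Min(V)$. By Proposition \ref{local} and \eqref{product}, $\ell=0$ at all places of $F$. Lemma \ref{toric} gives $F=\phi^{-1}(F_0)$ with $\phi=\prod_{w\in\RR}\phi_w^{n_w}$. From \eqref{degphi} and \eqref{reduced} we get $o_w(n_w)=0$ for all $w$. By Lemma \ref{hexagon}~(i),
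\[
|n_w|\,\|w\|\leq\frac{2a}{\sqrt3\,\|m\|}\qquad\text{for all }w\in\RR .
\]
This leaves finitely many possibilities for $\phi$, which proves (i). \qed

\section{Walls and characters of the contact Cremona group}\label{Walls}

\subsection{Walls}
The group $\Cont(\kk)$ acts on the functions on $\MM$ by $g\cdot\delta=\delta\circ g^{-1}$.

\begin{definition}
Let $v\in\RR$ be long. A \emph{wall of type $v$} is a function $\delta=\pm\,g\cdot\delta_v$, $g\in\Cont(\kk)$, considered up to sign.
\end{definition}

A wall may have more than one type. The functions $\mu$ and $\vol$ are invariant under $\Cont(\kk)$, and $\Min$ is equivariant. So parts (ii) and (iii) of Theorem \ref{rigid}, and the finiteness in part (i), hold with any wall of type $v$ in place of $\delta_v$.

For a polarization $F$, put
\[
\MM_F=\{V\in\MM\mid\kk(V)=F\}.
\]
This set is nonempty and closed under products.

\begin{lemma}\label{side}
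Each wall $\delta$ is either positive on all of $\MM_F$ or negative on all of $\MM_F$.
\end{lemma}

\begin{proof}
We have $\mu(V)=0$ for $V\in\MM_F$. By Theorem \ref{rigid}~(iii), $\delta$ has no zero on $\MM_F$. If $A,B\in\MM_F$ satisfied $\delta(A)<0<\delta(B)$, then $A^{\delta(B)}B^{-\delta(A)}$ would be such a zero.
\end{proof}

We say that a wall \emph{separates} $F$ and $F'$ if it has opposite signs on $\MM_F$ and $\MM_{F'}$. Let $W(F,F')$ be the set of these walls. Denoting symmetric difference by $\triangle$, we have
\begin{equation}\label{cocycle}
\begin{gathered}
W(F,F'')=W(F,F')\mathbin{\triangle}W(F',F''),\\
W(g(F),g(F'))=g\cdot W(F,F').
\end{gathered}
\end{equation}

\subsection{Finiteness of the set of separating walls}
For $A\in\MM_F$ and $B\in\MM_{F'}$, define
\[
\mu_{A,B}(s)=\min_P\big((1-s)\deg_PA+s\deg_PB\big),\qquad 0\leq s\leq1,
\]
where $P$ runs over all polarizations. A subset of $\N^2$ has finitely many minimal elements for the product order. So $\mu_{A,B}$ is the minimum of finitely many affine functions. In particular, it is concave and has finitely many corners.

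\begin{proposition}\label{finite}
Let $A\in\MM_F$, $B\in\MM_{F'}$ and $\delta\in W(F,F')$. There are coprime positive integers $i,j$ such that:
\begin{enumerate}
\item[(i)] $\delta(A^iB^j)=0$;
\item[(ii)] $\Min(A^iB^j)$ is finite and contains $P,P'$ with $\delta=\deg_P-\deg_{P'}$;
\item[(iii)] $\mu_{A,B}$ has a corner at $j/(i+j)$.
\end{enumerate}
Consequently, $W(F,F')$ is finite.
\end{proposition}

\begin{proof}
The integers $\delta(A)$ and $\delta(B)$ have opposite signs, which gives (i). Since $\kk(A^iB^j)\supseteq F$, Theorem \ref{rigid} applies and gives (ii).

The affine functions of $s$ attached to $P$ and $P'$ lie above $\mu_{A,B}$ and agree with it at $j/(i+j)$. They are different, because $\delta(A)\neq0$. This proves (iii).

By (iii), there are finitely many possible pairs $(i,j)$. By (ii), each pair comes from finitely many walls.
\end{proof}

\subsection{The characters}
Let $I$ be the set of orbits of $\Cont(\kk)$ on the set of walls. It is countable, since each orbit contains some $\delta_v$. For $O\in I$ and $g\in\Cont(\kk)$, put
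\[
\chi_O(g)=\big|O\cap W(F_0,g(F_0))\big|\bmod2 .
\]

\begin{theorem}\label{character}
The map $\chi=(\chi_O)_{O\in I}$ is a homomorphism from $\Cont(\kk)$ to $\bigoplus_I\Z/2$. It vanishes on the point transformations.
\end{theorem}

\begin{proof}
By Proposition \ref{finite}, $\chi$ is well defined and takes values in the direct sum. By \eqref{cocycle},
\[
W(F_0,gh(F_0))=W(F_0,g(F_0))\mathbin{\triangle}g\cdot W(F_0,h(F_0)).
\]
Intersecting with an orbit $O$ gives $\chi_O(gh)=\chi_O(g)+\chi_O(h)$. The point transformations preserve $F_0$, and $W(F_0,F_0)$ is empty.
\end{proof}

\section{Application to Klein's conjecture}\label{Klein}

\subsection{Transformations of bounded degree}
The volume estimate in Theorem \ref{rigid} limits the walls that a map of given degree can cross.

\begin{proposition}\label{bounded}
Let $g\in\Cont(\kk)$, and assume that $g$ and $g^{-1}$ have degree at most $D$. If a wall of type $v$ separates $F_0$ and $g(F_0)$, then $\|v\|^2\leq6D^3$.
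\end{proposition}

\begin{proof}
Let $A=\Span(1,x,y)$ and $B=g(A)$. After clearing denominators, $B$ is spanned by polynomials of degree at most $D$ in $x,y,p$. Hence $\deg_0B\leq D$. In the same way, $\deg_{g(F_0)}A=\deg_0g^{-1}(A)\leq D$.

The wall vanishes at $V=A^iB^j$ for some $i,j>0$. Put $k=\min(i,j)$. Computing the degrees of $V$ with respect to $F_0$ and $g(F_0)$ gives $\mu(V)\leq kD$.

Since $g(F_0)\neq F_0$, one of $g(x),g(y)$ is transcendental over $F_0$. So $AB$ contains $1$ and three algebraically independent elements, and $\vol(AB)\geq1/6$. As $V\supseteq(AB)^k$, Theorem \ref{rigid}~(iii) yields
\[
\frac{k^3}{6}\leq\vol V\leq\frac{k^3D^3}{\|v\|^2}. \qedhere
\]
\end{proof}

\subsection{The walls crossed by $\phi_v$}

\begin{proposition}\label{onewall}
For each long $v\in\RR$, the set $W(F_0,\phi_v^{-1}(F_0))$ consists of the single wall $\delta_v$.
\end{proposition}

\begin{proof}
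Put $F_1=\phi_v^{-1}(F_0)$, so that $\delta_v=\deg_{F_0}-\deg_{F_1}$. Consider
\[
A=\Span(1,\sigma_1,\sigma_2,\sigma_3,\sigma_4)\in\MM_{F_0},\qquad B=\phi_v^{-1}(A)\in\MM_{F_1}.
\]
The space $A$ is its own integral form, of degree $0$, and its support is stable under $m\mapsto-m$. For this form,
\[
o_w(n)=-|n|\,h(w),\qquad\text{where }h(w)=\max_{m\in\Supp A}\pair{w}{m}>0.
\]
By \eqref{degphi}, $\deg_{F_1}A=\deg_{F_0}B=3h(v)$. So $\delta_v$ separates $F_0$ and $F_1$, and $\delta_v(AB)=0$. More generally, for $\phi=\prod_{w\in\RR}\phi_w^{n_w}$,
\[
\deg_0\phi(AB)=3\big(|n_v|+|n_v-1|\big)h(v)+6\sum_{w\neq v}|n_w|\,h(w).
\]
This is smallest exactly for $\phi=1$ and $\phi=\phi_v$. Theorem \ref{rigid}~(i) now gives
\[
\Min(AB)=\{F_0,F_1\}.
\]

It follows that $\mu_{A,B}(s)\leq3h(v)\min(s,1-s)$, with equality at $s=0,\frac12,1$. By concavity, equality holds for all $s$, so the only corner is at $\frac12$. By Proposition \ref{finite}, each wall in $W(F_0,F_1)$ is the difference of the degree functions of the two elements of $\Min(AB)$. Thus it equals $\pm\delta_v$.
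\end{proof}

\subsection{Proof of Theorem B}\label{proofB}
First let $\kk$ be algebraically closed, and take $\chi$ from Theorem \ref{character}. For a long $v$, let $O(v)\in I$ be the orbit of $\delta_v$. By Proposition \ref{onewall}, $\chi(\phi_v)=\chi(\phi_v^{-1})$ is the basis vector indexed by $O(v)$. Since $\phi_{\pm\rho^iv}=\phi_v^{\pm1}$, this proves (iii). Every orbit has the form $O(v)$, so $\chi$ is surjective.

If $O(v')=O(v)$, then the wall $\delta_v$ also has type $v'$. Proposition \ref{bounded}, applied to $g=\phi_v^{-1}$, bounds $\|v'\|$ in terms of $v$. So the map $v\mapsto O(v)$ has finite fibers, and $I$ is countably infinite.

The Legendre transformation is an involution of degree $2$, and $6\cdot2^3<300$. By Proposition \ref{bounded}, no wall separates $F_0$ from its image under this map. Together with Theorem \ref{character}, this proves (i).

If $g$ has degree at most $d$, then $g^{-1}$ has degree at most $d^2$ by B\'ezout's theorem. By Proposition \ref{bounded}, $\chi(g)$ lies in the finite subgroup spanned by the basis vectors indexed by the $O(v)$ with $\|v\|^2\leq6d^6$. This proves (ii).

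Finally, let $\kk$ be any field of characteristic $0$. Restrict $\chi$ from $\Cont(\overline{\kk})$ to its subgroup $\Cont(\kk)$. The identifications \eqref{xy}, \eqref{lambda} and the maps \eqref{phi} are defined over $\Q$, so all $\phi_v$ belong to $\Cont(\kk)$. The restriction is therefore surjective and satisfies (i)--(iii). \qed

\begin{remark}
The counterexamples come from projective duality on quotients of the plane. Let $\kk$ be algebraically closed. Take homogeneous coordinates $X_i$ on $\PP^2$ and dual coordinates $Y_i$ on the dual plane $\check\PP^2$. The formulas
\[
z^m=\prod_iX_i^{\pair{\rho^iv}{m}},\qquad\theta_{\rho^iv}=X_iY_i
\]
identify $K$ with the field of $G$-invariant rational functions on the flag variety $\sum_iX_iY_i=0$. Here $G\subset PGL_3(\kk)$ is generated by a diagonal subgroup of order $\|v\|^2$ and the cyclic permutation. Under this identification,
\[
F_0=\kk(\PP^2)^G\qquad\text{and}\qquad\phi_v^{-1}(F_0)=\kk(\check\PP^2)^G .
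\]
\end{remark}

For any finite $G\subset PGL_3(\mathbb{C})$, the surfaces $\PP^2/G$ and $\check\PP^2/G$ are rational. Duality therefore defines an element of $\Cont(\mathbb{C})$, up to point transformations on both sides. Our results do not provide a generating set for $\Cont(\mathbb{C})$, but they suggest the following replacement for Klein's conjecture.

\begin{problem}
Is $\Cont(\mathbb{C})$ generated by the point transformations and the dualities between $\PP^2/G$ and $\check\PP^2/G$ for all finite subgroups $G\subset PGL_3(\mathbb{C})$?
\end{problem}

\end{document}
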